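\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Symplectic $G$-manifolds and the Jordan property]{Symplectic $G$-manifolds, birational groups and the Jordan property}
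\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the symplectomorphism group of a closed symplectic manifold need not be Jordan: this fails for every product form on $T^4\times\s^2$. More generally, we determine the families of finite groups which act on a single closed symplectic manifold. They are exactly the families which act birationally on a single complex variety. We also compare symplectic actions with smooth and holomorphic ones. For every $c$ we construct a closed manifold with free smooth actions of $p$-groups of nilpotency class $c$ for all large primes $p$, which disproves the conjecture that class two suffices for smooth actions. Finally, we construct a symplectic rational $G$-surface which is not K\"ahler.
\end{abstract}
\maketitle

\section{Introduction}

A {\bf symplectic $G$-manifold} is a closed symplectic manifold $(X,\omega)$ together with an effective action of a finite group $G$ by symplectomorphisms. For rational surfaces, Chen, Li and Wu \cite{CLW} showed that these objects follow the pattern of birational geometry. The minimal ones are monotone or are $G$-conic bundles, and the groups are subject to the restrictions known for finite subgroups of the plane Cremona group \cite{DI}.

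This paper is concerned with the form which this analogy takes in arbitrary dimension. One can not expect a list of groups for each manifold. The usual substitute, going back to Jordan, Ghys and Serre, is to describe the groups up to subgroups of bounded index. We consider the following problems:

\begin{enumerate}[(1)]
\item decide whether the finite groups acting on a given $(X,\omega)$ are always Abelian up to bounded index;
\item determine the families of finite groups which act on some fixed $(X,\omega)$, and compare them with those of birational geometry;
\item compare symplectic actions with smooth and with holomorphic actions.
\end{enumerate}

We answer (1) in the negative and solve (2) completely. Regarding (3), we give examples which separate the symplectic category from both of the others.

\subsection{The setup}
Manifolds are connected and varieties are complex and irreducible. A {\it product form} on $T^{2a}\times\CP^b$ is the sum of a translation-invariant symplectic form on the torus and a positive multiple of the Fubini--Study form. No rationality is assumed. A group has {\it class at most two} if its commutator subgroup is central. The basic example is the Heisenberg group of order $n^3$,
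$$
H_n=\langle u,v,z\mid u^n=v^n=z^n=1,\ vu=zuv,\ z\text{ central}\rangle .
$$

\begin{definition}
A group $\Gamma$ is {\it Jordan} if there is a constant $C$ such that every finite subgroup of $\Gamma$ has an Abelian subgroup of index at most $C$. A family $\F$ of finite groups is {\it realized} in $\Gamma$ if each member of $\F$ is isomorphic to a subgroup of $\Gamma$.
\end{definition}

We recall what is known in the various categories.

\begin{itemize}
\item {\it Holomorphic.} The automorphism group of a projective or compact K\"ahler manifold is Jordan \cite{MZ,K}.

\item {\it Birational.} The plane Cremona group is Jordan \cite{Se}, but Zarhin \cite{Z} showed that $\Bir(E\times\CP^1)$ is not, for an elliptic curve $E$. By work of Guld \cite{G1,G2}, building on Prokhorov--Shramov \cite{PS}, the finite subgroups of $\Bir(V)$ for a fixed variety $V$ have a bounded number of generators and contain subgroups of bounded index and class at most two. Conversely, D.~R.~Szab\'o \cite{Sz} showed that for each $r$, the finite groups of class at most two with $r$ generators are realized in some $\Bir(V)$, and also in some $\Diff(M)$ with $M$ closed.

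\item {\it Smooth.} Csik\'os, Pyber and E.~Szab\'o showed that $\Diff(T^2\times\s^2)$ is not Jordan \cite{CPS1}, and that the finite groups acting on a fixed closed manifold are nilpotent up to bounded index \cite{CPS2}.

\item {\it Symplectic.} Mundet i Riera proved that $\Symp(T^2\times\s^2,\omega)$ is Jordan for every $\omega$ \cite{M1}. He also proved that $\Ham(X,\omega)$ is always Jordan, and that $\Symp(X,\omega)$ is Jordan if $b_1(X)=0$ \cite{M2}. With S\'aez-Calvo he showed that $\Symp(X,\omega)$ is Jordan for every closed symplectic $4$-manifold \cite{MS}. In general, the finite subgroups of $\Symp(X,\omega)$ contain subgroups of bounded index and class at most two with a bounded number of generators \cite{M2}.
\end{itemize}

\subsection{The Jordan property}
These results leave open whether $\Symp(X,\omega)$ is Jordan for every closed symplectic manifold; see \cite{M1,M2} and the survey \cite{M3}. Our first theorem shows that it is not, already in dimension six.

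\begin{theorem}\label{t:jordan}
Let $\omega$ be any product form on $X=T^4\times\s^2$.
\begin{enumerate}[(1)]
\item $\Symp(X,\omega)$ contains $H_n$ for every odd $n$. In particular, it is not Jordan.
\item $\Ham(X,\omega)$ contains infinitely many maximal tori, no two of which are conjugate in $\Diff(X)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] Taking products, we obtain closed K\"ahler manifolds with non-Jordan symplectomorphism group in every even real dimension $\geq 6$. Both parts of the theorem fail in dimension four, by \cite{MS} and by Pinsonnault \cite{P} respectively.

\item[(b)] The underlying smooth actions are those of \cite{Z,CPS1}, multiplied by a torus. They are $G$-conic bundles without singular fibers, and Thurston's construction \cite{T} gives each of them an invariant symplectic form. The content of the theorem is that one form serves for all $n$.

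\item[(c)] Over a $2$-dimensional base this is impossible, because the fixed sections become very negative as $n$ grows and must still have positive area. This is the mechanism of \cite{M1}, and the gap function of \cite{CLW} measures a constraint of the same kind. Over $T^4$ we avoid it by pulling the bundle back along a projection whose fibers are nearly Lagrangian. The idea is related to Weinstein's observation that minimal coupling over a cotangent bundle does not depend on the connection \cite{We}.
\end{itemize}
\end{remark}

\subsection{The groups}
The same method realizes every family of groups which is not excluded by \cite{M2}.

\begin{theorem}\label{t:universal}
For every $r\geq1$ there is a $b$ with the following property. For any product form $\omega$ on $T^{2r}\times\CP^b$, the group $\Symp(T^{2r}\times\CP^b,\omega)$ contains every finite group of class at most two which is generated by $r$ elements.
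\end{theorem}

\begin{theorem}\label{t:families}
For a family $\F$ of finite groups, the following are equivalent.
\begin{enumerate}[(1)]
\item $\F$ is realized in $\Symp(X,\omega)$ for some closed symplectic manifold $(X,\omega)$.
\item $\F$ is realized in $\Bir(V)$ for some variety $V$.
\item There are $r$ and $C$ such that each member of $\F$ has a subgroup of index at most $C$ which has class at most two and is generated by $r$ elements.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] Thus the analogy of \cite{CLW} holds in general at the level of groups. The algebraic counterpart of the symplectomorphism group is the birational group, and not the automorphism group.

\item[(b)] The new implication is $(3)\Rightarrow(1)$. The implication $(1)\Rightarrow(3)$ is from \cite{M2}, and $(2)\Leftrightarrow(3)$ is from \cite{G1,G2,Sz}. Theorem \ref{t:universal} is the symplectic version of the main result of \cite{Sz}, and the use of $K$-theory and Waring's problem in its proof is taken from there.
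\end{itemize}
\end{remark}

\subsection{Comparing the three categories}
It has been conjectured that class two also suffices for smooth actions, so that the smooth constructions of \cite{Sz} would be sharp; see \cite{Sz} and compare \cite{CPS2,M3}. This is true in dimension four \cite{MS}. We show that it is false in general.

\begin{theorem}\label{t:smooth}
For every $c\geq1$ there is a closed smooth manifold $M$ such that, for every sufficiently large prime $p$, some group $G_p$ of order $p^{c+1}$ and nilpotency class $c$ acts smoothly and freely on $M$.
\end{theorem}

Proper subgroups of $G_p$ have index at least $p$. So for $c\geq3$ the family $\{G_p\}$ is realized in $\Diff(M)$, but in no $\Bir(V)$ and in no $\Symp(X,\omega)$ with $X$ closed. It does act symplectically on $T^*M$, so closedness is essential in Theorem \ref{t:families}.

On the other side, the symplectic and K\"ahler categories already differ for rational $G$-surfaces.

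\begin{theorem}\label{t:nonkahler}
Let $X=\CP^2\#12\overline{\CP^2}$ and $G=\Z_3\times\Z_3$. There is a symplectic rational $G$-surface $((X,\omega),G)$ such that $\omega$ tames no $G$-invariant complex structure on $X$.
\end{theorem}

The smooth action here is algebraic. We do not classify symplectic rational $G$-surfaces in this paper, but the theorem shows that the equivariant symplectic cone of \cite{CLW} can contain classes which are not represented by any invariant K\"ahler form. For a related phenomenon without a group action, on an irrational surface, see Cascini--Panov \cite{CP}.

\vspace{2mm}

The paper is organized as follows. Section 2 contains the construction of invariant forms in a prescribed isotopy class. In Section 3 we apply it to prove Theorems \ref{t:jordan}, \ref{t:universal} and \ref{t:families}. Section 4, which is independent of the previous two, contains the proofs of Theorems \ref{t:smooth} and \ref{t:nonkahler}.

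\section{The invariant symplectic structures}

\subsection{Preliminary lemmas on fibered actions}
Let $Q=\R^k/\Z^k$, and let $(F,\sigma)$ be a closed symplectic manifold. We also write $\sigma$ for its pull-back to any product with $F$.

\begin{definition}
A smooth action of a compact Lie group $G$ on $Q\times F$ is {\it fibered} if it fixes the class $[\sigma]\in H^2(Q\times F;\R)$ and has the form
$$
g(q,x)=(q+\rho(g),\varphi_{g,q}(x)),
$$
where $\rho:G\to Q$ is a homomorphism and each $\varphi_{g,q}$ preserves $\sigma$.
\end{definition}

\begin{lemma}\label{l:unitary}
Let $G$ act by unitary bundle automorphisms, covering translations, on a Hermitian vector bundle $V\to Q$ of rank $b+1$. Suppose that $V$ is trivial as a non-equivariant bundle. Then any unitary trivialization turns the action on $\P(V)$ into a fibered action on $Q\times\CP^b$, for $\sigma$ any positive multiple of the Fubini--Study form.
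\end{lemma}

\begin{proof}
The maps $\varphi_{g,q}$ are projective unitary, so they preserve $\sigma$. The class $[\sigma]$ is a multiple of the first Chern class of the tautological line bundle on $\P(V)$, and this bundle is $G$-equivariant.
\end{proof}

\begin{lemma}\label{l:basis}
Let $\Pi$ be a real-valued skew-symmetric form on $\Z^{2a}$, let $k\leq a$, and let $\epsilon>0$. There is a basis $\xi_1,\dots,\xi_{2a}$ of $\Z^{2a}$ such that $|\Pi(\xi_i,\xi_j)|<\epsilon$ for all $i,j\leq k$.
\end{lemma}

\begin{proof}
Let $\xi_1$ be any primitive vector. Suppose that $2\leq j\leq k$ and that $\xi_1,\dots,\xi_{j-1}$ have been chosen as part of a basis. Let $\Lambda$ be a complement of their span, and consider
$$
\Lambda\to\R^{j-1},\qquad \eta\mapsto\big(\Pi(\xi_1,\eta),\dots,\Pi(\xi_{j-1},\eta)\big).
$$
The rank of $\Lambda$ is $2a-j+1>j-1$, so this map is not injective with discrete image. Hence some nonzero $\eta\in\Lambda$ has an image whose coordinates are all less than $\epsilon$ in absolute value. We take $\xi_j$ to be the primitive vector of which $\eta$ is a positive multiple.
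\end{proof}

\subsection{Fixing the symplectic form}
The following proposition is the key step. Note that the target manifold and its symplectic form do not depend on the action.

\begin{proposition}\label{p:main}
Let $a\geq k$, and let $\omega_0$ be any translation-invariant symplectic form on $T^{2a}$. Given a fibered action of $G$ on $Q\times F$, let $G$ act on $Q\times T^{2a-k}\times F$, trivially on the middle factor. Then this action is smoothly conjugate to a symplectic action on $(T^{2a}\times F,\omega_0+\sigma)$.
\end{proposition}

\begin{proof}
Let $\tau$ be the average over $G$ of the form $\sigma$ on $Q\times F$. It is closed, $G$-invariant and cohomologous to $\sigma$, and it restricts to $\sigma$ on each fiber $\{q\}\times F$. Set
$$
\tau_t=(1-t)\sigma+t\tau,\qquad 0\leq t\leq1.
$$
Each $\tau_t$ is nondegenerate on the fibers. So at a point $(q,x)$, every $v\in\R^k=T_qQ$ has a unique lift $(v,h_t(v))$ which is $\tau_t$-orthogonal to the fiber. Define a skew-symmetric $k\times k$ matrix $R=R(t,q,x)$ by
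$$
\tau_t\big((v,h_t(v)),(w,h_t(w))\big)=v^TRw .
$$
By compactness, $R$ is uniformly bounded. We may therefore fix $\epsilon>0$ such that $I+R\Theta$ is invertible for all $(t,q,x)$ and all $k\times k$ matrices $\Theta$ with entries less than $\epsilon$ in absolute value.

Write $T^{2a}=\R^{2a}/\Z^{2a}$, and let $S$ be the matrix of $\omega_0$. We apply Lemma \ref{l:basis} to the form $\Pi(\xi,\eta)=\xi S^{-1}\eta^T$ on integral row vectors. The resulting basis defines an isomorphism of Lie groups $T^{2a}\cong Q\times T^{2a-k}$. Its first component $\xi:T^{2a}\to Q$ is given by the $k\times2a$ matrix $\Xi$ with rows $\xi_1,\dots,\xi_k$, and the entries of $\Xi S^{-1}\Xi^T$ are less than $\epsilon$ in absolute value. We use this isomorphism to transport the action to $T^{2a}\times F$. It then covers translations of $T^{2a}$, so it preserves $\omega_0$.

With this understood, consider the closed forms
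$$
\Omega_t=\omega_0+(\xi\times\mathrm{id}_F)^*\tau_t
$$
on $T^{2a}\times F$. They are cohomologous, $\Omega_0=\omega_0+\sigma$, and $\Omega_1$ is $G$-invariant. We claim that they are all nondegenerate.

Indeed, $\Omega_t$ restricts to $\sigma$ on each fiber. The $\Omega_t$-orthogonal complement of the fiber consists of the vectors $(y,h_t(\Xi y))$ with $y\in\R^{2a}$. On this complement, $\Omega_t$ has the matrix $S+\Xi^TR\,\Xi$. By Sylvester's determinant identity,
$$
\det\big(S+\Xi^TR\,\Xi\big)=\det S\cdot\det\big(I+R\,\Xi S^{-1}\Xi^T\big)\neq0 .
$$
This proves the claim. Moser's theorem now gives a diffeomorphism $\phi$ with $\phi^*\Omega_1=\Omega_0$, and the action $g\mapsto\phi^{-1}g\phi$ preserves $\omega_0+\sigma$.
\end{proof}

\section{The structure of $G$}

\subsection{Proof of Theorem \ref{t:jordan}}
Let $L_n\to Q=\R^2/\Z^2$ be the quotient of $\R^2\times\C$ by the two commuting maps
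$$
(x,y,w)\mapsto(x+1,y,w),\qquad (x,y,w)\mapsto(x,y+1,e^{2\pi inx}w).
$$
It is a Hermitian line bundle of degree $\pm n$. The maps
$$
u(x,y,w)=\big(x+\tfrac1n,y,w\big),\qquad v(x,y,w)=\big(x,y+\tfrac1n,e^{2\pi ix}w\big)
$$
commute with both identifications, so they descend to $L_n$. There they satisfy $u^n=v^n=1$ and $vu=e^{2\pi i/n}uv$, and they generate a copy of $H_n$.

The bundle $V=L_n\oplus L_n^{-1}$ is $H_n$-equivariant. It is trivial as a non-equivariant bundle, since $c_1(V)=0$ and $Q$ is a surface. An element of $H_n$ which acts trivially on $Q$ is a scalar $\lambda$ with $\lambda^n=1$, and it acts on $V$ by $\mathrm{diag}(\lambda,\lambda^{-1})$. So the action on $\P(V)$ is effective when $n$ is odd.

By Lemma \ref{l:unitary} and Proposition \ref{p:main}, with $k=a=2$, the group $H_n$ embeds in $\Symp(X,\omega)$. For a prime $p$, every Abelian subgroup of $H_p$ has index at least $p$. This proves (1).

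For (2), we apply the same two results to the circle which acts on $V$ by $\mathrm{diag}(\lambda,1)$. We obtain an effective symplectic circle action on $(X,\omega)$. Its fixed-point set consists of two copies of $T^4$, whose normal bundles have Euler classes of divisibility exactly $2n$. So the circles obtained for different $n$ are not conjugate in $\Diff(X)$.

Let $T'$ be one of the fixed components. The closed $1$-form dual to the generating vector field vanishes along $T'$, and $T'$ carries $H_1(X)$. Hence the action is Hamiltonian. Any torus in $\Ham(X,\omega)$ which contains this circle acts on $T'$ in a Hamiltonian fashion, so it has a fixed point there. A torus action on $T^4$ with a fixed point is trivial. The torus therefore acts faithfully on a normal plane of $T'$, so it is $1$-dimensional. Thus our circles are maximal tori. \qed

\subsection{Proof of Theorem \ref{t:universal}}
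Let $G$ be a finite group of class at most two generated by $r$ elements, and let $Z$ be its center. The group $[G,G]$ is Abelian and is generated by $\binom r2$ elements. Hence every subgroup of $G$, and in particular $Z$, is generated by $\ell=r(r+1)/2$ elements. Write
$$
A=G/Z=\bigoplus_{i=1}^r\Z/n_i\Z,\qquad Q=\prod_{i=1}^r\R/n_i\Z,
$$
where $n_i\geq1$. Then $A$ acts freely on the $r$-torus $Q$ by translations. We denote the quotient map by $\pi:Q\to\bar Q=\R^r/\Z^r$.

\begin{lemma}\label{l:line}
For every character $\chi:Z\to\s^1$ there is a $G$-equivariant Hermitian line bundle $L_\chi\to Q$ on which $Z$ acts by $\chi$.
\end{lemma}

\begin{proof}
Let $G_\chi=(G\times\s^1)/\{(z,\chi(z)^{-1}):z\in Z\}$, which is a central extension of $A$ by $\s^1$. Since $\s^1$ is divisible, the standard generators of $A$ lift to elements $g_i$ with
\begin{equation}\label{e:relations}
g_i^{n_i}=1,\qquad g_ig_j=e^{2\pi\sqrt{-1}\,c_{ij}}g_jg_i\quad(i<j),
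\end{equation}
for some $c_{ij}\in\Q$. Necessarily $n_ic_{ij}$ and $n_jc_{ij}$ are integers. The group $G_\chi$ is generated by the central circle and the $g_i$, with defining relations \eqref{e:relations}.

Let $e_1,\dots,e_r$ be the standard basis of $\R^r$. On $\R^r\times\C$, define
$$
\gamma_i(x,w)=\Big(x+e_i,\ \exp\Big(2\pi\sqrt{-1}\sum_{j>i}c_{ij}x_j\Big)w\Big).
$$
These maps satisfy the commutation relations in \eqref{e:relations}. It follows that each $\gamma_i^{n_i}$ commutes with all the $\gamma_j$. The quotient of $\R^r\times\C$ by the $\gamma_i^{n_i}$ is a line bundle over $Q$. The group $G_\chi$ acts on it, with $g_i$ acting by $\gamma_i$ and $\s^1$ acting by scalars.
\end{proof}

We have to complete these line bundles to a trivial bundle of bounded rank. As in \cite{Sz}, this comes down to a congruence.

\begin{lemma}\label{l:waring}
There is an $s$, depending only on $r$, with the following property. For every $m\geq1$ there are non-negative integers $k_1=1,k_2,\dots,k_s$ such that
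$$
\sum_{i=1}^s\binom{k_i}{j}\equiv0\pmod m\qquad\text{for }j=1,\dots,r.
$$
\end{lemma}

\begin{proof}
By the Hilbert--Waring theorem \cite{Hi}, there is a $w_j$ such that every non-negative integer is a sum of $w_j$ $j$-th powers of non-negative integers. We apply this to $r!\,m-1$. We obtain a list $S_j$ of $w_j+1$ non-negative integers, including $1$, whose $j$-th powers add up to $r!\,m$.

Let $k_1,\dots,k_s$ be the list of all products of one term from each of $S_1,\dots,S_r$. It has $s=\prod_j(w_j+1)$ terms and includes $1$. Its $j$-th power sum is the product of the $j$-th power sums of $S_1,\dots,S_r$, so it is divisible by $r!\,m$ for every $1\leq j\leq r$. The lemma follows, because $j!\binom kj$ is an integral polynomial in $k$ of degree $j$ without constant term.
\end{proof}

The map $\pi^*:\tilde K(\bar Q)\to\tilde K(Q)$ on reduced complex $K$-theory is a rational isomorphism of finitely generated groups. So its image contains $m\tilde K(Q)$ for some $m\geq1$. Let $k_1,\dots,k_s$ be given by Lemma \ref{l:waring} for this $m$. For any line bundle $L$ on $Q$, the class $x=[L]-1$ satisfies $x^{r+1}=0$, and therefore
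\begin{equation}\label{e:K}
\sum_{i=1}^s\big([L^{k_i}]-1\big)=\sum_{j=1}^r\sum_{i=1}^s\binom{k_i}{j}x^j\ \in\ m\tilde K(Q).
\end{equation}

Choose characters $\chi_1,\dots,\chi_\ell$ of $Z$ whose kernels have trivial intersection, and set
$$
V_0=\bigoplus_{\nu=1}^{\ell}\bigoplus_{i=1}^sL_{\chi_\nu}^{k_i}.
$$
By \eqref{e:K}, the reduced class of $V_0$ is pulled back from $\bar Q$. Every reduced class on the $r$-dimensional complex $\bar Q$ is represented by a bundle of rank $r$. So there is a Hermitian bundle $W\to\bar Q$ of rank $r$ such that $V=V_0\oplus\pi^*W$ is stably trivial. Since its rank is at least $\dim Q$, the bundle $V$ is trivial.

The group $G$ acts on $\pi^*W$ through $A$, so it acts unitarily on $V$. Suppose that $g$ acts trivially on $\P(V)$. Then $g\in Z$, and $g$ acts on $V$ by scalars. These scalars equal $1$, because $g$ is the identity on $\pi^*W$. As $k_1=1$, we get $\chi_\nu(g)=1$ for all $\nu$, so $g=1$. Thus the action on $\P(V)$ is effective.

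The rank of $V$ is $b+1=\ell s+r$, which depends only on $r$. Lemma \ref{l:unitary} and Proposition \ref{p:main}, with $k=a=r$, complete the proof. \qed

\subsection{Proof of Theorem \ref{t:families}}
We use the following three results.

\begin{itemize}
\item \cite{M2}: For a closed symplectic $2n$-manifold $(X,\omega)$ there is a $C$ such that every finite subgroup of $\Symp(X,\omega)$ has a subgroup of index at most $C$ and class at most two, generated by $b_1(X)+n$ elements.
\item \cite{G1,G2}: For a variety $V$ there are $r$ and $C$ such that every finite subgroup of $\Bir(V)$ is generated by $r$ elements and has a subgroup of index at most $C$ and class at most two.
\item \cite{Sz}: For every $\ell$ there is a variety $V$ such that $\Bir(V)$ contains every finite group of class at most two all of whose subgroups are generated by $\ell$ elements.
\end{itemize}

The first two give $(1)\Rightarrow(3)$ and $(2)\Rightarrow(3)$.

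Now assume (3). Let $G\in\F$, and let $N\subset G$ be a subgroup as in (3), of index $d\leq C$. Recall that $G$ embeds in the wreath product $N^d\rtimes S_d$. By Theorem \ref{t:universal}, $N$ embeds in $\Symp(X_0,\omega)$, where $X_0=T^{2r}\times\CP^b$ has a fixed product form $\omega$. So the wreath product acts effectively and symplectically on $X_0^d$, and hence on $X_0^C$. This gives (1). The same argument with the third result, for $\ell=r(r+1)/2$, gives (2). \qed

\section{Smooth and holomorphic actions}

\subsection{An algebraic model}
The groups in Theorem \ref{t:smooth} will act on a mapping torus. For this we need a finite complex with a free action of $T^c$, together with a self-map which is homotopic to the identity but twists the action by a unipotent Jordan block. We first construct its rational homotopy type. Killing a system of parameters by odd spheres is a familiar device, cf.\ \cite{BC}. The point here is to choose the parameters so that the twist is invisible on the spheres.

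Let $R=\Q[t_1,\dots,t_c]$ with $\deg t_k=2$, and let $\delta$ be the derivation of $R$ with
$$
\delta t_1=0,\qquad \delta t_k=t_{k-1}\quad(k>1).
$$
We also give $t_k$ the {\it weight} $2^{c-k}$. Let $f_1,\dots,f_s$ be all the monomials of weight $2^c$. Each has at least two factors, and they include a power of every $t_k$.

\begin{lemma}\label{l:ideal}
We have $\delta f_i=\sum_ja_{ij}f_j$, where $a_{ij}\in R$ is homogeneous of degree $\deg f_i-\deg f_j$ and is a sum of terms of positive weight.
\end{lemma}

\begin{proof}
The derivation $\delta$ preserves degree and strictly raises weight. So it suffices to show that every monomial of weight greater than $2^c$ is divisible by some $f_j$. Multiply its factors one at a time, in order of non-increasing weight. Before each step, both the weight accumulated so far and $2^c$ are multiples of the weight of the next factor. Hence the accumulated weight takes the value $2^c$ at some step.
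\end{proof}

Consider the differential graded algebra
$$
\A=R\otimes\Lambda(e_1,\dots,e_s),\qquad dt_k=0,\quad de_i=f_i,
$$
where $\deg e_i=\deg f_i-1\geq3$. It is a simply connected minimal Sullivan algebra. Its cohomology is a finitely generated $R$-module annihilated by all the $f_i$, so it is finite-dimensional.

We extend $\delta$ to a derivation of $\A$ of degree $0$ by setting $\delta e_i=\sum_ja_{ij}e_j$. It commutes with $d$, by Lemma \ref{l:ideal}. If we give each $e_i$ the weight $2^c$, then $\delta$ still raises weight, so it is nilpotent in each degree. Thus $\exp\delta$ is a unipotent automorphism of $\A$. Moreover,
\begin{equation}\label{e:invisible}
\delta\A\subset(t_1,\dots,t_c)\A .
\end{equation}

For a space $Y$, let $\E(Y)$ be the group of homotopy classes of self-equivalences of $Y$. We use the following results of Sullivan \cite[\S10]{Su} and Wilkerson \cite{Wi}.

\begin{itemize}
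\item A simply connected minimal algebra of finite type with finite-dimensional cohomology is the minimal model of a simply connected finite complex.
\item Let $Y$ be a simply connected finite complex. Then $\E(Y_\Q)$ is a linear algebraic group over $\Q$, which is a quotient of the automorphism group of the minimal model. The map $\E(Y)\to\E(Y_\Q)$ has finite kernel, and its image is an arithmetic subgroup.
\end{itemize}

\begin{proposition}\label{p:twist}
There exist a finite complex $B$, a principal bundle $W\to B$ for the torus $T=T^c$, an automorphism $U$ of $T$, and a map $\psi:W\to W$, such that
\begin{enumerate}[(1)]
\item $W$ is simply connected, and $\psi$ is homotopic to the identity;
\item $\psi(tw)=U(t)\psi(w)$ for all $t\in T$ and $w\in W$;
\item $(U-1)^c=0$ and $(U-1)^{c-1}\neq0$ on $\pi_1(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be a simply connected finite complex with minimal model $\A$. Every unipotent rational element of an algebraic group has a positive power in any given arithmetic subgroup. So there is a homotopy equivalence $h:B\to B$ which is rationally given by $\exp(m\delta)$ for some $m\geq1$. It acts on the lattice $\Lambda=H^2(B;\Z)\cong\Z^c$ unipotently, with a single Jordan block.

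Let $T=\Hom(\Lambda,\s^1)$, and let $\varpi:W\to B$ be the principal $T$-bundle classified by the identity of $\Lambda$. Then $W$ is simply connected and has the homotopy type of a finite complex. Let $U$ be the automorphism of $T$ dual to $h^*$; it satisfies (3). The bundle $h^*W$ is obtained from $W$ by changing the structure group by $U$. Hence $h$ lifts to a homotopy equivalence $\psi:W\to W$ satisfying (2).

The map $\varpi$ is rationally modelled by the quotient
$$
q:\A\to\A/(t_1,\dots,t_c)=\Lambda(e_1,\dots,e_s).
$$
By \eqref{e:invisible} we have $q\circ\exp(m\delta)=q$. So $\varpi\psi=h\varpi$ is rationally homotopic to $\varpi$. Now $W_\Q\to B_\Q$ is a principal $K(\Q^c,1)$-fibration, and $H^1(W;\Q)=0$. Hence a map $W_\Q\to B_\Q$ has at most one lift up to homotopy. It follows that $\psi$ lies in the kernel of $\E(W)\to\E(W_\Q)$, which is finite. We achieve (1) by replacing $\psi$ and $U$ with a positive power, which preserves (2) and (3).
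\end{proof}

\subsection{Proof of Theorem \ref{t:smooth}}
Let $p\geq c$ be a prime such that $(U-1)^{c-1}\not\equiv0\pmod p$. This excludes only finitely many primes. Let $T[p]\cong(\Z_p)^c$ be the $p$-torsion subgroup of $T$. On $T[p]$ we have $U^p-1=(U-1)^p=0$, so we may form
$$
G_p=T[p]\rtimes_U\Z_p .
$$
The $(j+1)$-st term of its lower central series is $(U-1)^jT[p]$ for $j\geq1$. Thus $G_p$ has order $p^{c+1}$ and class exactly $c$.

We glue $p$ mapping cylinders of $\psi$ in a cycle:
$$
Y_p=\big(W\times[0,1]\times\Z_p\big)\big/\big((w,1,i)\sim(\psi(w),0,i+1)\big).
$$
Let $t\in T[p]$ act on the $i$-th cylinder by $U^i(t)$, and let $\Z_p$ permute the cylinders cyclically. By Proposition \ref{p:twist}(2), this defines a free action of $G_p$ on $Y_p$. By Proposition \ref{p:twist}(1), $Y_p$ is homotopy equivalent to $W\times\s^1$.

The quotient $Y_p/G_p$ is the mapping torus of a self-map of $W/T[p]$, which is a $c$-torus bundle over $B$. So it is homotopy equivalent to a finite simplicial complex of dimension at most $d=\dim B+c+1$. Embed this complex in $\R^{2d+2}$ and take a smooth regular neighborhood. Let $V_p$ be the $G_p$-covering of this neighborhood which corresponds to $Y_p$. Then $V_p$ is a compact parallelizable $(2d+2)$-manifold with a free smooth $G_p$-action. Since the complex has codimension at least $3$, the boundary $\partial V_p$ is connected and $\pi_1(\partial V_p)\cong\pi_1(V_p)$.

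It remains to see that $V_p$ does not depend on $p$. Fix a finite complex $K\simeq W\times\s^1$ of dimension at most $d$. There is a homotopy equivalence $K\to V_p$, and it is simple because the Whitehead group of $\pi_1(K)=\Z$ vanishes.

Recall that an $n$-dimensional {\it thickening} of $K$ is a compact smooth $n$-manifold $V$ with $\pi_1(\partial V)\cong\pi_1(V)$, together with a simple homotopy equivalence $K\to V$. By Wall \cite{Wa}, when $n\geq\max(2\dim K+1,6)$, a thickening is determined up to diffeomorphism by its stable tangent bundle in $[K,BO]$. Hence all the $V_p$ are diffeomorphic, and we take $M=\partial V_p$. \qed

\subsection{Proof of Theorem \ref{t:nonkahler}}
Let $\zeta=e^{2\pi i/3}$, and let $G\subset PGL(3)$ be generated by
$$
[x,y,z]\mapsto[x,\zeta y,\zeta^2z],\qquad [x,y,z]\mapsto[y,z,x].
$$
Exactly twelve points of $\CP^2$ have nontrivial stabilizer. They are the triple points of the nine lines
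$$
(x^3-y^3)(y^3-z^3)(z^3-x^3)=0 .
$$
Each line contains four of these points, the lines meet nowhere else, and $G$ permutes the lines freely.

Let $X$ be the blow-up of the twelve points, with line class $H$, exceptional classes $E_1,\dots,E_{12}$ and canonical class $K=-3H+\sum E_j$. At each of the twelve points the stabilizer acts with two distinct eigenvalues, so no nontrivial element of $G$ fixes a curve in $X$ pointwise. The proper transforms $L_1,\dots,L_9$ of the lines are disjoint $(-3)$-curves. Set
$$
A=4H-\sum_jE_j,\qquad\text{so that}\qquad 3A=3H+\sum_iL_i .
$$
Then $A^2=4$ and $A\cdot L_i=0$, and $A$ is positive on every other irreducible curve.

\begin{lemma}\label{l:class}
There is a $G$-invariant symplectic form $\omega$ on $X$ with $[\omega]=A$ and $K_\omega=K$.
\end{lemma}

\begin{proof}
Contracting the $L_i$ gives a projective orbifold $\bar X$ with nine singular points of type $\frac13(1,1)$, which are permuted freely by $G$. By the Nakai--Moishezon criterion, $A$ descends to an ample class on $\bar X$. Choose a $G$-invariant orbifold K\"ahler form in this class, and remove a free orbit of small orbifold Darboux balls centered at the singular points. Each boundary component is the lens space $L(3,1)$ with its standard contact structure.

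This contact structure is obtained by Legendrian surgery on an unknot with Thurston--Bennequin number $-2$ and rotation number $\pm1$ \cite{Ho}. So it has a Stein filling diffeomorphic to the disc bundle $D$ of Euler number $-3$ over $\s^2$, whose canonical class takes the value $\pm1$ on the zero section \cite{Go}. We glue in a rescaled copy of this filling, with a collar from the symplectization, at one boundary component. We use $G$ to do the same at the other eight.

The mapping class group of $L(3,1)$ is generated by complex conjugation \cite{Bo}, which extends over $D$. Hence the resulting symplectic $G$-manifold is equivariantly diffeomorphic to $X$, by a diffeomorphism which is the identity outside the disc bundles around the $L_i$. Let $\omega$ be the form obtained on $X$.

The class $[\omega]$ agrees with $A$ outside the disc bundles, and it vanishes on each $L_i$ because the filling is exact. So $[\omega]=A$. Similarly, $K_\omega=K+\sum n_iL_i$ for some integers $n_i$. Since $K_\omega\cdot L_i=1-3n_i=\pm1$, all the $n_i$ vanish.
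\end{proof}

Suppose that $\omega$ tames a $G$-invariant complex structure $J$. The canonical class of $(X,J)$ is $K$. Since $b_1(X)=0$ and $b^+(X)=1$, we have $q=p_g=0$. So every integral class is the class of a holomorphic line bundle, and $(X,J)$ is projective.

We have $\chi(E_j)=1$ and $A\cdot(K-E_j)=-1<0$. By Riemann--Roch and Serre duality, $E_j$ is effective. All curves have positive integral area and $A\cdot E_j=1$, so $E_j$ is the class of an irreducible curve. By adjunction it is a $(-1)$-curve. These twelve curves are disjoint and are permuted by $G$. Contracting them gives a surface with $b_2=1$ and canonical class $-3H$, where $A\cdot H>0$. This surface is therefore $\CP^2$.

The induced holomorphic $G$-action on $\CP^2$ has no fixed curves, so it is not diagonalizable. Up to conjugacy, the only non-diagonalizable subgroup $\Z_3\times\Z_3$ of $PGL(3)$ is the one we started with. Each class $E_j$ is fixed by a subgroup of order $3$, so the twelve blown-up points are again the twelve points with nontrivial stabilizer. Four of them lie on a line. Its proper transform is a $J$-holomorphic curve whose $\omega$-area is
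$$
A\cdot(H-E_{j_1}-E_{j_2}-E_{j_3}-E_{j_4})=0 .
$$
This is a contradiction, and the proof of Theorem \ref{t:nonkahler} is complete. \qed

\end{document}
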